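# A Finite-Dimensional Perspective on Nesterov Acceleration

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine how fast a smooth convex function can be minimized in every dimension. With $k$ queries in dimension $n$, smoothness constant $L$, initial distance $R$ and condition number $\kappa\in[2,\infty]$, the best possible worst-case error is

$$\frac{LR^2}{k^2}\,\exp\Big(-\Theta\Big(\frac kn+\frac k{\sqrt\kappa}\Big)\Big)$$

up to a universal factor. The lower bound holds for randomized algorithms with arbitrary local information. It shows that a single random function of at most $\sqrt\kappa$ variables enforces Nesterov's rate at all iterations. The upper bound is attained by an accelerated scheme whose momentum is the mean of a log-concave density. This closes a gap that goes back to Nemirovsky and Yudin. The same arguments give the optimal rate for convex functions with a Lipschitz derivative of any order.

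## 1. Introduction

The accelerated gradient method (Nesterov, 1983) minimizes a smooth convex function at the rate $1/k^2$, and a strongly convex one at the rate $\exp(-ck/\sqrt\kappa)$. These rates are usually regarded as the natural limit of gradient-based optimization, and much work has gone into explaining them. Su et al. (2016) and Wibisono et al. (2016) study continuous-time limits, and Allen-Zhu and Orecchia (2017) couple gradient and mirror steps. Muehlebach and Jordan (2019) obtain the method by discretizing a mass-spring-damper system, and trace acceleration to the curvature-dependent damping that a look-ahead gradient creates. The heavy-ball method lacks this term and fails to accelerate (Goujaud et al., 2025; Ma and Zhang, 2026).

The standard evidence that these rates are a limit has a weakness: the dimension must grow with the number of iterations. This applies to the classical bounds (Nesterov, 2004), to their exact versions (Drori and Taylor, 2022), and to bounds for randomized algorithms (Woodworth and Srebro, 2017; Braverman et al., 2020). The convergence rate of a dynamical system, however, concerns one problem of fixed dimension over an unlimited time. Arjevani et al. (2016) and Muehlebach and Jordan (2020) obtain lower bounds of this kind by restricting the form of the algorithm.

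Without such restrictions the dimension matters. Quadratics are solved in about $n$ steps, and the center-of-gravity method (Levin, 1965; Newman, 1965) converges at the rate $\exp(-ck/n)$ for any $\kappa$. Nemirovsky and Yudin (1983, Ch. 7) give a fixed-dimension lower bound for deterministic methods, which misses the known iteration counts by a factor $\log\min\{n,\sqrt\kappa\}$. There is also a gap on the algorithmic side. The center-of-gravity bound needs on the order of $n\log n$ queries to match what acceleration achieves with $n$. Bubeck and Lee (2016) and, for nonsmooth problems, Rodomanov and Nesterov (2023) combine gradient steps with cutting planes. To our knowledge, neither gap has been closed.

In this article we close both. The lower bound covers randomized algorithms and derivatives of all orders. The result also extends to functions with a Lipschitz $p$-th derivative. For these, the rate $k^{-(3p+1)/2}$ was known to be optimal in high dimension (Monteiro and Svaiter, 2013; Arjevani et al., 2019; Kovalev and Gasnikov, 2022; Carmon et al., 2022), and for randomized algorithms up to logarithms (Garg et al., 2021).

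*Notation and outline:* The Euclidean norm is $|\cdot|$, the maximum norm is $\|\cdot\|_\infty$, and higher derivatives are measured in the Euclidean operator norm. We write $f^*$ for the minimum of $f$. The integer $p\ge1$ is the order of smoothness, and $\omega:=(3p+1)/2$. Nesterov's setting is $p=1$, $\omega=2$. The positive constants $c$ and $C$ depend only on $p$ and may change from line to line.

Sec. 2 introduces the oracle model and states the main result. Sec. 3 presents the algorithm and interprets it. Sec. 4 constructs the hard function. Sec. 5 gives a scalar example, which covers small condition numbers. Sec. 6 concludes, and the longer proofs are in the appendix.

## 2. Oracle model

Fix $L,R>0$. Let $\mathcal F_p(n,\kappa)$ be the class of convex functions $f:\mathbb R^n\to\mathbb R$ that have an $L$-Lipschitz $p$-th derivative and a minimizer $x^*$ with $|x^*|\le R$. For $p=1$ we let $\kappa\in[2,\infty]$ and require $f$ to be $(L/\kappa)$-strongly convex. For $p\ge2$ we set $\kappa=\infty$. The parameters of the class are known to the algorithm.

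An algorithm generates points $x_1,x_2,\dots$. Each point may depend on internal randomness and on the germs of $f$ at the earlier points, that is, on $f$ in arbitrarily small neighborhoods of them. The output after $k$ queries is $x_{k+1}$. Memory and arithmetic are unrestricted.

**Theorem 2.1.** *For all $n,k\ge1$ and all admissible $\kappa$, the following holds.*

*(i) A deterministic algorithm that uses $k$ evaluations of $f$ and its first $p$ derivatives guarantees, for every $f\in\mathcal F_p(n,\kappa)$,*

$$f(x_{k+1})-f^*\le C\,\frac{LR^{p+1}}{k^\omega}\exp\Big(-c\Big(\frac kn+\frac k{\sqrt\kappa}\Big)\Big).$$

*(ii) For every randomized algorithm there is an $f\in\mathcal F_p(n,\kappa)$ such that, with probability at least $1/2$,*

$$f(x_{k+1})-f^*\ge c\,\frac{LR^{p+1}}{k^\omega}\exp\Big(-C\Big(\frac kn+\frac k{\sqrt\kappa}\Big)\Big).$$

The theorem has the following consequences.

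- Let $m=\min\{n,\sqrt\kappa\}$. For $\varepsilon\le cLR^{p+1}$, the number of queries needed to reach accuracy $\varepsilon$ is, up to constant factors,
$$m\,\log\Big(1+\frac1m\Big(\frac{LR^{p+1}}{\varepsilon}\Big)^{1/\omega}\Big).$$
This follows by inverting the two bounds, using $s/(1+s)\le\log(1+s)\le s/\sqrt{1+s}$.
- In a fixed dimension, Nesterov's linear rate has the optimal order as $k\to\infty$ if and only if $n$ is at least of order $\sqrt\kappa$.
- Randomization and derivatives of order higher than $p$ change only the constants, in every dimension.

## 3. The accelerated dynamics

For $x\in\mathbb R^n$, let $x^+$ be a global minimizer in $y$ of the $p$-th order Taylor polynomial of $f$ at $x$ plus $\frac{2L}{(p+1)!}|y-x|^{p+1}$. This is the tensor step of Nesterov (2021). For $p=1$ it is the gradient step $x^+=x-\nabla f(x)/(2L)$. We use only one property of it, which is verified in App. A.1:

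$$a\,|\nabla f(x^+)|\le\langle\nabla f(x^+),x-x^+\rangle+L(3a)^{p+1}\qquad\text{for all }a\ge0.\tag{1}$$

The state of the algorithm consists of a position $y_t$ and a probability density $\rho_t$ on $\mathbb R^n$. Given a target accuracy $\varepsilon$ and a parameter $\tau\in(0,1]$, set

$$\gamma:=\frac1{3\tau}\Big(\frac{\tau\varepsilon}{2L}\Big)^{\frac1{p+1}},\qquad \sigma^2:=\frac{\gamma^2}{100}+\frac{R^2}n,\qquad\rho_0:=\mathcal N(0,\sigma^2I).$$

With $z_t$ the mean of $\rho_t$, one step reads

$$v_t=y_t+\tau(z_t-y_t),\qquad g_t=\nabla f(v_t^+),\qquad y_{t+1}\in\operatorname*{argmin}_{y\in\{y_t,\,v_t^+\}}f(y),\tag{2}$$

$$\beta_t=\frac{f(y_t)-f(y_{t+1})}\tau+\gamma|g_t|,\qquad\rho_{t+1}(x)\propto\rho_t(x)\,\exp\Big(\min\Big\{1,\frac{\langle g_t,z_t-x\rangle}{\beta_t}\Big\}\Big).\tag{3}$$

Each step uses two queries. If $g_t=0$, the algorithm stops at a minimizer. The dynamics can be interpreted as follows.

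- The difference $z_t-y_t$ acts as a velocity, and the step in (2) starts from a look-ahead point. This is the mechanism behind the curvature-dependent damping of Muehlebach and Jordan (2019).
- Without the minimum in (3), $\rho_t$ would remain Gaussian with a fixed covariance. Then $z_{t+1}=z_t-\sigma^2g_t/\beta_t$, which is an accelerated gradient scheme with normalized steps.
- With the minimum, the update is a softened cut through the mean, and $\rho_t$ can concentrate. A hard cut would be invalid, since $x^*$ may lie on either side. However, $x^*$ can lie on the wrong side only in steps in which $f$ drops substantially.

The following proposition is proved in App. A.1.

**Proposition 3.1.** *Let $f\in\mathcal F_p(n,\infty)$. If $f(y_T)-f^*>\varepsilon$, then*

$$T\le\frac{40}\tau\log\frac{f(y_0)-f^*}\varepsilon+\frac{5n}2\log\Big(1+\frac{100R^2}{n\gamma^2}\Big).\tag{4}$$

The last term is at most $250R^2/\gamma^2$, which gives the dimension-free accelerated rate. It also grows only logarithmically in $1/\gamma$, which gives the linear rate. App. A.2 derives Theorem 2.1(i) from (4).

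The exact mean is not needed. The proof works for any $z_t$ such that every half-space containing $z_t$ has $\rho_t$-mass at least $0.36$. Such points can be found by sampling, as in Bertsimas and Vempala (2004), without further queries to $f$.

## 4. The lower bound

We prove a statement that is stronger than Theorem 2.1(ii): one distribution of functions is hard for all algorithms at all times.

**Proposition 4.1.** *Let $1\le m\le\min\{n,\sqrt\kappa\}$. There is a probability distribution on $\mathcal F_p(n,\kappa)$ such that for every algorithm and every $\eta\in(0,1)$, with probability at least $1-\eta$,*

$$f(x_k)-f^*\ge c\,\frac{LR^{p+1}}{m^\omega}\exp\Big(-C\,\frac{k+\log(1/\eta)}m\Big)\qquad\text{for all }k\ge1.$$

Theorem 2.1(ii) follows by taking $m=\min\{n,\sqrt\kappa,k\}$ and $\eta=1/2$, and evaluating the bound at $k+1$.

The construction hides the minimizer one digit at a time. This idea is classical for nonsmooth problems (Nemirovsky and Yudin, 1983; Braun et al., 2017). Local smoothing of a maximum is due to Guzmán and Nemirovski (2015), and Agarwal and Hazan (2018) smooth by repeated convolution. The difficulty is that smoothing exposes all nearly maximal pieces at once. We must control this leak at infinitely many scales, without spare dimensions and without a loss in the condition number.

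Fix an integer $d\ge1$ and let $M:=100d$. Let $\mu:=1/M$ if $p=1$, and $\mu:=0$ otherwise. Draw $u^0,u^1,\dots\in\mathbb R^d$ with all entries independent and uniform on the grid

$$\mathcal G:=\{-1+(2l-1)/M:\ l=1,\dots,M\}.$$

Define

$$r_j:=100^{-j},\qquad q_0:=0,\qquad q_{j+1}:=q_j+r_ju^j,\qquad b_j:=\frac18\sum_{l\ge j}r_l^{p+1}.$$

Let the variables $\xi_{j,i,\pm}\in[-1,1]$ be independent. Each is a sum of $p$ independent variables with density $p\cos^2(\pi ps/2)$ on $[-1/p,1/p]$. The function at level $j$, and the objective, are

$$\Phi_j^\xi(x):=\frac\mu2|x-q_j|^2-b_j+r_j^p\max_{i\le d,\,\pm}\Big\{\pm(x-q_{j+1})_i+\frac{r_j}M\,\xi_{j,i,\pm}\Big\},$$

$$f(x):=\mathbb E_\xi\,\sup_{j\ge0}\Phi_j^\xi(x).\tag{5}$$

The expectation is over $\xi$ only, so $f$ is determined by the digits $u^j$. Let $x^*:=\lim_jq_j$, and define the *depth* of a point $x\ne x^*$ as

$$J(x):=\min\{j\ge0:\ \|x-q_{j+1}\|_\infty>r_j/4\}.$$

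The next two propositions are proved in App. A.3 and App. A.4.

**Proposition 4.2.** *For every choice of the digits, the following holds.*

*(a) The function $f$ is convex, and $\mu$-strongly convex if $\mu>0$. It attains its minimum $0$ at $x^*$, and $|x^*|\le R_0:=2\sqrt d$. Its $p$-th derivative is Lipschitz with constant $L_0:=(2\cdot10^5\,pd)^p$.*

*(b) If $x\ne x^*$ has depth $J$, then $f(x)\ge r_J^{p+1}/10$.*

*(c) Let $y:=(x-q_J)/r_J$. The germ of $f$ at $x$ is determined by $J$, by $u^0,\dots,u^{J-1}$, and by the pairs $(i,u_i^J)$ with $|y_i-u^J_i|\ge\|y-u^J\|_\infty-2/M$.*

**Proposition 4.3.** *For every algorithm applied to (5), with probability at least $1-\eta$,*

$$J(x_k)\le\frac{10k+5\log(1/\eta)}d\qquad\text{for all }k\ge1.$$

The reason is that a query exposes only a bounded number of new entries on average. At most $4d$ candidate values fall in the smoothing window of (c). As long as a coordinate is largely unexplored, each of its candidates is correct with probability at most $2/M$.

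**Proof of Prop. 4.1.** Let $\kappa_0:=2\cdot10^7$. The case $\kappa<\kappa_0$ is treated in Sec. 5. Otherwise take $d:=\max\{1,\lfloor m/\sqrt{\kappa_0}\rfloor\}$. Then $cm\le d\le n$, and for $p=1$ we have $L_0/\mu=\kappa_0d^2\le\kappa$.

Extend $f$ to $\mathbb R^n$ by adding $\mu/2$ times the squared norm of the remaining coordinates. These coordinates carry no information. The rescaled function

$$x\mapsto\frac{LR^{p+1}}{L_0R_0^{p+1}}\,f\Big(\frac{R_0}Rx\Big)$$

belongs to $\mathcal F_p(n,\kappa)$, and $L_0R_0^{p+1}=Cd^\omega$. The claim follows from Prop. 4.2(b) and Prop. 4.3. ∎

## 5. Scalar example

This section illustrates the cascade in one dimension and proves Prop. 4.1 for $p=1$ and $2\le\kappa<\kappa_0$.

Fix a smooth function $\psi$ supported in $[-1,1]$ with $\psi(s)=s$ on $[-\frac12,\frac12]$. Fix $\alpha\in(0,\frac13]$ with $\alpha\max|\psi''|\le\frac13$. Let $s_0,s_1,\dots$ be independent uniform signs. In this section, set $r_j:=(\alpha/2)^j$, $q_0:=0$ and $q_{j+1}:=q_j+\alpha s_jr_j$, and define

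$$f(x):=\frac34x^2-\frac{3\alpha}2\sum_{j\ge0}s_jr_j^2\,\psi\Big(\frac{x-q_j}{r_j}\Big).$$

The $j$-th term is supported in $I_j:=[q_j-r_j,q_j+r_j]$. It is affine on the middle half of $I_j$, which contains $I_{j+1}$. At each point, therefore, at most one term has a nonzero second derivative. It follows that $f$ is $2$-smooth and $1$-strongly convex.

Direct substitution shows that $f'$ vanishes at $x^*=\lim_jq_j\in[-1,1]$. If $x\notin I_j$, then $|x-x^*|\ge r_j/2$, so $f(x)-f^*\ge r_j^2/8$. In this case the germ of $f$ at $x$ depends only on $s_0,\dots,s_{j-1}$.

Suppose that the first $j$ signs have been revealed. As long as the current query lies in $I_j$, reveal $s_j$ and increase $j$. The two candidates for $I_{j+1}$ are disjoint, so a query reveals more than $l$ new signs with conditional probability at most $2^{-l}$.

Let $S_k$ be the number of signs revealed after $k$ queries. Then $(3/2)^{S_k}3^{-k}$ is a supermartingale. By Ville's maximal inequality, with probability at least $1-\eta$ we have $S_k\le3(k+\log(1/\eta))$ for all $k$. Since $x_k\notin I_{S_k}$,

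$$f(x_k)-f^*\ge\tfrac18(\alpha/2)^{6(k+\log(1/\eta))}.$$

Add half the squared norm of the other $n-1$ coordinates and rescale. Since $1\le m\le\sqrt{\kappa_0}$, this proves Prop. 4.1 in the remaining case. ∎

## 6. Conclusions

We have determined the oracle complexity of smooth convex minimization, up to constant factors, as a joint function of the dimension, the condition number and the accuracy. Nesterov's rate is a limit for all algorithms, over an unlimited time horizon, already in dimension $\sqrt\kappa$. In lower dimensions, acceleration and volume reduction can be combined so that their gains multiply.

The constants in the two bounds are far apart, and we have not tried to optimize them. Our results count queries only, and the dynamics (2) and (3) are much more expensive per step than a momentum method. It remains open whether a scheme with a simple rank-one update of a mass matrix attains the same rate.

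## A. Appendix

### A.1. Proof of Prop. 3.1

We first verify (1). Let $r:=|x^+-x|$ and $g:=\nabla f(x^+)$. Stationarity of $x^+$ and Taylor's theorem give

$$\Big|g+\frac{2L}{p!}r^{p-1}(x^+-x)\Big|\le\frac{Lr^p}{p!}.$$

Hence $|g|\le3Lr^p/p!$ and $\langle g,x-x^+\rangle\ge Lr^{p+1}/p!$. If $r\ge3a$, the first term on the right of (1) bounds $a|g|$. Otherwise the second term does.

Write $\Delta_t:=f(y_t)-f^*$ and $\delta_t:=f(y_t)-f(y_{t+1})\ge0$. By assumption, $\Delta_t>\varepsilon$ for all $t\le T$. Take the tangent inequality at $v_t^+$, evaluated at $y_t$ and at $x^*$, with weights $1-\tau$ and $\tau$. This yields

$$f(y_t)-\tau\Delta_t\ge f(v_t^+)+\langle g_t,v_t-v_t^+\rangle-\tau\langle g_t,z_t-x^*\rangle.$$

By (1) with $a=\tau\gamma$, we have $\langle g_t,v_t-v_t^+\rangle\ge\tau\gamma|g_t|-\tau\varepsilon/2$. Since $f(v_t^+)\ge f(y_{t+1})$, it follows that

$$\langle g_t,z_t-x^*\rangle\ge\frac{\Delta_t}2-\frac{\delta_t}\tau+\gamma|g_t|.\tag{6}$$

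The right side of (6) is always at least $-\beta_t$. It is at least $\beta_t$ whenever $\delta_t\le\tau\Delta_t/4$. Let $D$ be the number of steps $t<T$ with $\delta_t>\tau\Delta_t/4$. Each such step multiplies $\Delta_t$ by at most $1-\tau/4$, so

$$D\le\frac4\tau\log\frac{\Delta_0}\varepsilon.\tag{7}$$

Let $w_t(x)$ be the exponential factor in (3), and let $W:=\int\rho_0\prod_{t<T}w_t$. We bound $W$ from both sides.

Each $w_t$ is log-concave, and hence so is each $\rho_t$. By Grünbaum's inequality, a half-space containing the mean of a log-concave density has mass at least $1/e>0.36$ (Lovász and Vempala, 2007, Lemma 5.12). We have $w_t\le1$ on such a half-space and $w_t\le e$ everywhere. Thus $\int\rho_tw_t\le0.36+0.64e<e^{0.75}$, and

$$\log W\le0.75\,T.\tag{8}$$

For the other direction we compare with $\rho^*:=\mathcal N(x^*,\gamma^2I/100)$, as in the analysis of Bayesian prediction by Kakade and Ng (2004). Jensen's inequality gives

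$$\log W\ge\sum_{t<T}\mathbb E_{\rho^*}\log w_t-\mathrm{KL}(\rho^*\|\rho_0).$$

The choice of $\sigma$ and the bound $|x^*|\le R$ imply

$$\mathrm{KL}(\rho^*\|\rho_0)\le K:=\frac n2\log\Big(1+\frac{100R^2}{n\gamma^2}\Big).$$

Moreover, $\log w_t(x)\ge\log w_t(x^*)-\langle g_t,x-x^*\rangle_+/\beta_t$. Since $\beta_t\ge\gamma|g_t|$, the last term has $\rho^*$-mean at most $1/(10\sqrt{2\pi})<0.04$. By (6), $\log w_t(x^*)=1$ in at least $T-D$ steps, and $\log w_t(x^*)\ge-1$ in the others. Therefore

$$\log W\ge0.96\,T-2D-K.$$

Together with (8), this gives $T\le10D+5K$. Inserting (7) yields (4). ∎

### A.2. Proof of Theorem 2.1(i)

Rescale so that $L=R=1$, and first let $\kappa=\infty$. Start from $y=0^+$. Convexity and (1) with $a=1$ give

$$f(y)-f^*\le\langle\nabla f(y),y\rangle+|\nabla f(y)|\le B:=3^{p+1}.$$

For $h\ge1$ and $s\ge0$, choose $\tau=1/h$ and $\varepsilon=h^{-\omega}e^{-s}$. Since $\omega+1=3(p+1)/2$,

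$$\gamma^{-2}=9h(2e^s)^{2/(p+1)}\le18he^s.$$

By Prop. 3.1, a run that starts with error at most $Bh^{-\omega}$ reaches error $\varepsilon$ within

$$1+40h(s+\log B)+\frac{5n}2\log\Big(1+\frac{1800he^s}n\Big)\tag{9}$$

steps.

Perform such runs with $s=0$ and $h=1,2,4,\dots$. Each run starts from the last position of the previous one, with a fresh density. This is permitted because $2^\omega\le B$. Since $\log(1+a)\le a$, each run takes at most $Ch$ steps. Thus $k$ queries give error at most $Ck^{-\omega}$, which proves the claim for $k\le Cn$.

For larger $k$, first reach error $n^{-\omega}$ with $Cn$ queries. Then perform one run with $h=n$. By (9), it takes at most $Cn(1+s)$ steps, so we can afford $s=ck/n$. The resulting error is

$$n^{-\omega}e^{-ck/n}=k^{-\omega}(k/n)^\omega e^{-ck/n}\le Ck^{-\omega}e^{-ck/(2n)}.$$

Now let $p=1$ and $\kappa<\infty$. If $n\le\sqrt\kappa$ or $k\le C\sqrt\kappa$, the bound already proved suffices. Otherwise we restart. With $C\sqrt\kappa$ queries the error drops to $1/(8\kappa)$. By strong convexity, the distance to $x^*$ is then at most $1/2$. Recentering and repeating gives, after $k$ queries, an error of at most

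$$C\kappa^{-1}e^{-ck/\sqrt\kappa}\le Ck^{-2}e^{-ck/(2\sqrt\kappa)}.$$

Since $1/n<1/\sqrt\kappa$ in this case, the claim follows. ∎

### A.3. Proof of Prop. 4.2

Let $D_j(x):=\|x-q_{j+1}\|_\infty$, and let $\Phi_j$ denote $\Phi_j^\xi$ at $\xi=0$. Then $|\Phi_j^\xi-\Phi_j|\le r_j^{p+1}/100$ and $|D_{j+1}-D_j|\le r_{j+1}$.

*Comparison of levels.* For $p=1$, the quadratic terms of $\Phi_j$ and $\Phi_{j+1}$ differ by

$$\Big|\mu\langle x-q_{j+1},r_ju^j\rangle+\frac\mu2|r_ju^j|^2\Big|\le\frac{r_j}{100}(D_j+r_j).$$

For $p\ge2$ these terms vanish. In all cases $r_{j+1}^pD_{j+1}\le r_j^p(D_j+r_j)/100$. Hence

$$\big|\Phi_j-\Phi_{j+1}-r_j^p(D_j-r_j/8)\big|\le r_j^p(D_j+r_j)/50.$$

Consequently, for every $\xi$,

$$D_j>\frac{r_j}4\ \Rightarrow\ \Phi_j^\xi>\Phi_{j+1}^\xi,\qquad\qquad D_j<\frac{r_j}{50}\ \Rightarrow\ \Phi_j^\xi<\Phi_{j+1}^\xi.\tag{10}$$

Indeed, the unperturbed functions differ by at least $0.08\,r_j^{p+1}$ in both cases. The perturbations total at most $0.02\,r_j^{p+1}$.

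Let $x\ne x^*$ have depth $J$. The depth is finite because $q_j\to x^*$. The inequality $D_j>r_j/4$ implies $D_{j+1}>r_{j+1}/4$. For $j\le J-2$ we have $D_j(x)\le\frac54r_{j+1}<r_j/50$. The inequality $D_J>r_J/4$, and these finitely many others, persist in a neighborhood of $x$. By (10), in this neighborhood and for every $\xi$, the supremum in (5) is attained at level $J-1$ or $J$. If $J=0$, it is attained at level $0$.

*Minimum and part (b).* Each $\Phi_j^\xi-\frac\mu2|\cdot|^2$ is convex, which gives the convexity claims. As $j\to\infty$, we have $\Phi_j^\xi(x)\to\frac\mu2|x-x^*|^2$, so $f\ge0$. Since $D_j(x^*)\le r_j/99$, (10) shows that $\Phi_j^\xi(x^*)$ increases to $0$. Thus $f(x^*)=0$. Also $|x^*|\le\sqrt d\sum_jr_j\le2\sqrt d$. At depth $J$,

$$f(x)\ge r_J^{p+1}\Big(\frac14-\frac1{8(1-10^{-4})}-\frac1{100}\Big)\ge\frac{r_J^{p+1}}{10}.$$

*Part (c).* Level $J-1$ is determined by $u^0,\dots,u^{J-1}$. At level $J$, consider a coordinate with $|y_i-u_i^J|<\|y-u^J\|_\infty-2/M$. In the normalized variable $y$, each perturbation has size at most $1/M$. Both pieces of this coordinate are therefore strictly dominated near $x$, uniformly in $\xi$. The remaining pieces depend only on the listed data.

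*Smoothness.* Near a point of depth $J$, write

$$f=\frac\mu2|\cdot-\,q_J|^2+G,\qquad G=\mathbb E_\xi\max_a\,(\ell_a+\nu_a\xi_a).$$

Here $a=(j,i,\pm)$ ranges over the pieces of levels $J-1$ and $J$, and $\nu_a=r_j^{p+1}/M$. Each $\ell_a$ is affine, with

$$\nabla\ell_a=\pm r_j^pe_i+\mu(q_J-q_j).$$

The last term vanishes unless $p=1$ and $j=J-1$. In that case its norm is at most $r_{J-1}/(100\sqrt d)$. Thus $|\nabla\ell_a|\le2(100r_J)^p$. The affine map $\Lambda:=(\ell_a/\nu_a)_a$ satisfies

$$|\Lambda(x+h)-\Lambda(x)|^2\le\Big(\frac{2M^2}{r_J^2}+\frac{3M^2}{(100r_J)^2}\Big)|h|^2\le\frac{4M^2}{r_J^2}|h|^2.$$

Let $\phi$ be the joint density of $(\xi_a)_a$. Let $\Psi(\zeta):=\nabla\ell_a$ for the index $a$ that maximizes $\nu_a\zeta_a$, which is unique for almost every $\zeta$. Then

$$\nabla G(x)=\int\Psi(\zeta)\,\phi(\zeta-\Lambda(x))\,d\zeta.\tag{11}$$

The density $\phi$ is the $p$-fold convolution of a product density $\phi_1$. The one-dimensional factors of $\phi_1$ have Fisher information $\pi^2p^2$. Their scores are independent and centered, so the Cauchy–Schwarz inequality gives

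$$\|\partial_h\phi_1\|_{L^1}\le\pi p|h|$$

for every direction $h$, whatever the number of pieces.

We differentiate (11) $l\le p$ times and place each derivative on a different convolution factor. This shows that $G$ is of class $C^{p+1}$ and that

$$\|\nabla^{l+1}G(x)\|\le2(100r_J)^p\Big(\frac{2\pi pM}{r_J}\Big)^l,\qquad0\le l\le p.\tag{12}$$

For $l=p$, the right side is $2(2\cdot10^4\pi pd)^p$, independently of $J$. Hence $\|\nabla^{p+1}f\|\le L_0$ away from $x^*$.

As $x\to x^*$, the depth tends to infinity. By (12), the derivatives of $f$ of orders $1,\dots,p$ then tend to zero. So $f$ is of class $C^p$ on all of $\mathbb R^d$. Integrating along segments shows that $\nabla^pf$ is $L_0$-Lipschitz. ∎

### A.4. Proof of Prop. 4.3

Condition on the internal randomness of the algorithm. We simulate the oracle by *tests* of the form "is $u_i^j=a$?", where $a\in\mathcal G$. A positive answer is a *hit*, and a negative answer is a *miss*.

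A query $x$ is processed for $j=0,1,\dots$ as follows. Put $y=(x-q_j)/r_j$, and order the pairs $(i,a)$ by decreasing distance $|y_i-a|$.

1. *Scan.* Test the pairs at distance greater than $1/4$, in this order, until the first hit.
2. *Opening.* If there is no hit, then $\|y-u^j\|_\infty\le1/4$. Declare level $j$ open, reveal $u^j$, and continue with level $j+1$.
3. *Window.* If the first hit occurs at distance $t$, then $j=J(x)$ and $t=\|y-u^j\|_\infty$. Test all remaining pairs at distance at least $t-2/M$, and stop.

By Prop. 4.2(c), the answers determine the germ of $f$ at $x$. Each query has at most one scan hit. It has at most $4d$ window tests, because the grid spacing is $2/M$ and each coordinate contributes two intervals of length $2/M$.

Given the history, the entries that have been neither hit nor revealed are independent and uniform on their untested values. Call a test *early* if it concerns such an entry, its value has not been tested before, and fewer than $M/2$ values of that entry have been tested. The conditional hit probability $\theta$ of an early test satisfies

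$$1/M\le\theta\le2/M.$$

At most $M/4+1\le M/2$ grid points lie within distance $1/4$ of a given number. So when a level is first opened, each of its $d$ entries has had either an early hit or $M/2$ early misses.

Define a process $Z$ that starts at $1$ and changes only at early tests. It is multiplied by the following factors:

| | miss | hit |
|---|---|---|
| scan | $1+\frac1{2M}$ | $\frac12$ |
| window | $\big(1+\frac1{2M}\big)e^{-3/M}$ | $2e^{-3/M}$ |

In a scan, the conditional mean of the factor is at most $1+\frac1{2M}-\frac\theta2\le1$. In a window, it is at most $(1+\frac1{2M}+\theta)e^{-3/M}\le1$. Thus $Z$ is a nonnegative supermartingale. By Ville's inequality, with probability at least $1-\eta$ it stays below $1/\eta$ forever.

Let $O_k$ be the number of open levels after $k$ queries. To bound $\log Z$ from below, credit $\log(1+\frac1{2M})$ to every early miss and $\log2$ to every early hit. Then charge $\log4$ for every early scan hit and $3/M$ for every early window test. These credits and charges add up to $\log Z$.

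Each entry of an open level has earned at least

$$\min\Big\{\log2,\ \frac M2\log\Big(1+\frac1{2M}\Big)\Big\}\ge\frac15.$$

Each query is charged at most $\log4+12d/M<2$. After $k$ queries, therefore,

$$\log Z\ge\frac{d\,O_k}5-2k.$$

A query at $x^*$ would open infinitely many levels and make $Z$ unbounded, so it has probability zero. Finally, $J(x_k)\le O_k$. On the event that $Z$ stays below $1/\eta$, we obtain

$$J(x_k)\le\frac{10k+5\log(1/\eta)}d$$

for all $k\ge1$. ∎
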